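# Global solutions and scattering for the 3D inviscid rotating Boussinesq equations with uniform potential vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inviscid rotating Boussinesq equations on $\mathbb R^3$ near a stably stratified state of rest, in the parameter range without three-wave resonances. If the rotation axis is not parallel to gravity, every small, smooth, localized perturbation with uniform Ertel potential vorticity is global and scatters. No symmetry is needed. If the potential vorticity anomaly has size $\eta$, the lifespan is at least $c\,\eta^{-1}\log\log\eta^{-1}$, uniformly over small wave amplitudes. For a vertical axis and uniform potential vorticity, we prove global existence and scattering for axisymmetric data. Without symmetry, sufficiently smooth data of size $\varepsilon$ have lifespan at least $\varepsilon^{-K}$, for any prescribed $K$.

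## 1. Introduction

Fix a buoyancy frequency $N>0$ and a Coriolis vector $\mathbf f\in\mathbb R^3$. We consider $U=(u,\theta):[0,T)\times\mathbb R^3\to\mathbb R^4$ solving

$$
\partial_tu+u\cdot\nabla u+\mathbf f\times u+\nabla P=N\theta e_3,\qquad
\partial_t\theta+u\cdot\nabla\theta+Nu_3=0,\qquad \operatorname{div}u=0. \tag{B}
$$

Write $\omega=\operatorname{curl}u$ and $D_t=\partial_t+u\cdot\nabla$. The equations give

$$D_t(Nx_3+\theta)=0,\qquad D_t(\mathbf f+\omega)=(\mathbf f+\omega)\cdot\nabla u+N\nabla\theta\times e_3 .$$

Hence Ertel's potential vorticity $(\mathbf f+\omega)\cdot(Ne_3+\nabla\theta)$ is transported. So is its deviation from the rest value:

$$
q=N\omega_3+\mathbf f\cdot\nabla\theta+\omega\cdot\nabla\theta,\qquad D_tq=0. \tag{1.1}
$$

The potential vorticity is *uniform* if $q=0$.

The linear terms of (B) are skew-symmetric, so the classical local theory [18] applies. Divergence-free data in $H^n$, $n\ge3$, give a unique maximal solution $U\in C([0,T^*);H^n)$. Its $L^2$ norm is conserved, and its $H^n$ norm is unbounded if $T^*<\infty$. Data of size $\varepsilon$ have $T^*\gtrsim\varepsilon^{-1}$. The problem is whether dispersion alone, with no viscosity or diffusion, can make small solutions global.

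### Previous results

- **Three dimensions.** Dutrifoy [2] used dispersion to justify the quasi-geostrophic limit of (B) for ill-prepared data; see also [3,4,5]. After rescaling, results of this type reach times $\varepsilon^{-1}$ multiplied by a slowly diverging factor. For $\mathbf f=0$, Jurja and Widmayer [7] list stability beyond the time scale $\varepsilon^{-1}$ as open.
- **Two dimensions, no rotation.** Elgindi and Widmayer [6] obtained $T^*\gtrsim\varepsilon^{-4/3}$. Jurja and Widmayer [7] obtained $T^*\gtrsim\varepsilon^{-2}$.
- **Uniform potential vorticity.** The closest result is due to Del Zotto, Melzi and Xiang [8]. They treat $x_2$-independent solutions of (B) with $\mathbf f=fe_3$, $N\neq|f|$, and $q$ zero or very small. They prove $T^*\gtrsim\varepsilon^{-4/3}$, and $T^*\gtrsim\varepsilon^{-2}$ when $\frac12<N/|f|<2$.
- **No stratification.** For the Euler–Coriolis system, small global solutions were constructed by Guo, Pausader and Widmayer [9] with axisymmetry, and by Ren and Tian [10] without it.

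To my knowledge, no small-data global existence and scattering theorem was known for the stratified system (B).

### New results

We assume throughout that

$$
N^2+|\mathbf f|^2<\tfrac52N|f_3|. \tag{NR}
$$

This is an open condition. For $\mathbf f=fe_3$ it reads $\frac12<N/|f|<2$, the known range without resonant wave triads [11].

Fix an integer $n\ge1000$; no attempt is made to minimize $n$. Put $\langle t\rangle=1+|t|$ and

$$\eta=\|q_0\|_{L^1}+\|q_0\|_{H^{n-1}},$$

with the convention $1/0=\infty$. A global solution *scatters* if its $L^2$ distance to some solution of the linearized system tends to zero as $t\to\infty$. The positive constants $\varepsilon_0,c,C$ below depend only on $N,\mathbf f,n$.

The first theorem concerns the full Coriolis force, whose axis is tilted relative to gravity.

**Theorem 1.** *Assume (NR) and $\mathbf f\times e_3\ne0$. Suppose that $\varepsilon:=\|U_0\|_{H^n}+\|U_0\|_{W^{7,6/5}}\le\varepsilon_0$.*

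*(a) If $q_0=0$, the solution is global, it scatters, and*
$$\|U(t)\|_{H^n}+\langle t\rangle^{2/3}\|U(t)\|_{W^{4,6}}\le C\varepsilon .$$

*(b) If $0<\eta\le\varepsilon_0$, then $T^*\ge c\,\eta^{-1}\log\log\eta^{-1}$.*

**Theorem 2.** *Let $\mathbf f=fe_3$ with $\frac12<N/|f|<2$ and $N\ne|f|$. Suppose that $\varepsilon:=\|U_0\|_{H^n}+\|U_0\|_{W^{7,1}}\le\varepsilon_0$.*

*(a) If $U_0$ is axisymmetric (swirl is allowed), then $T^*\ge\eta^{-1}$. If in addition $q_0=0$, the solution is global, it scatters, and*
$$\|U(t)\|_{W^{3,\infty}}\le C\varepsilon\langle t\rangle^{-1/2},\qquad \|U(t)\|_{H^n}\le C\varepsilon\langle t\rangle^{C\varepsilon^2}.$$

*(b) Without any symmetry, $T^*\ge\min(\eta^{-1},\varepsilon^{-n/40})$.*

For smoother data than those of [8], the method also replaces their time $\varepsilon^{-2}$ by an arbitrary power.

**Theorem 3.** *Let $N,f$ be as in Theorem 2. Let $U_0$ be independent of $x_2$, with $q_0=0$ and $\varepsilon:=\|U_0\|_{H^n(\mathbb R^2)}+\|U_0\|_{W^{7,1}(\mathbb R^2)}\le\varepsilon_0$. Then the solution exists and satisfies $\|U(t)\|_{H^n(\mathbb R^2)}\le C\varepsilon$ for $0\le t\le\varepsilon^{-n/70}$.*

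The data of Theorem 1(a) form a graph over all small linear wave data (Section 2.3). There are also explicit examples. For any $\phi\in C_c^\infty(\mathbb R^3)$, the data

$$u_0=\operatorname{curl}\operatorname{curl}(\phi e_3),\qquad\theta_0=0$$

have $q_0=0$. If $U$ solves (B), then $\lambda U(\lambda t,x)$ solves (B) with parameters $(\lambda\mathbf f,\lambda N)$. So these data, *of any size*, give global inviscid solutions once $\lambda$ is large. For a vertical axis we take $\phi$ axisymmetric.

I do not prove global existence outside (NR), for $q_0\neq0$, or for a vertical axis without symmetry.

### Method

The starting point is the strategy of Charve [1] for the viscous system. One splits the solution orthogonally into a quasi-geostrophic part and an oscillating part. The first is recovered from the potential vorticity by a Biot–Savart law and is controlled by a logarithmic estimate. The second is controlled by dispersion.

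We apply this splitting with the exact invariant (1.1) in place of the linearized potential vorticity. The quasi-geostrophic part is then a term of size $\eta$ plus a quadratic term. The quadratic wave interactions are removed by a normal form, following Shatah [12], and by a modified energy, in the spirit of [15].

The combination of $q=0$ with non-resonance appears in two dimensions in [8], as does a Laplace-transform relative of (2.9) below. The overall scheme is modelled on Guo's work on irrotational plasmas [13]. A lifespan governed by the vorticity alone was obtained for the Euler–Maxwell system by Ionescu and Lie [14].

The main additional ingredients are a quartic energy estimate with no loss of derivatives, the faster dispersion caused by a tilted axis, and a null structure in the axisymmetric case.

## 2. The decomposition

### 2.1 Notation and standard tools

We write $\|\cdot\|_p$ for the $L^p$ norm, $\xi_h=(\xi_1,\xi_2)$, and $\Delta_k$ ($k\in\mathbb Z$) for the homogeneous Littlewood–Paley projections. For a four-vector $F$, put $F\cdot\nabla=\sum_{j\le3}F_j\partial_j$. Define

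$$|F|_p=\|F\|_{W^{9,p}},\qquad \|F\|_{Y_p}=\sup_{k\in\mathbb Z}(1+2^k)^7\|\Delta_kF\|_p .$$

A *multiplier* is a Fourier multiplier $m$ whose matrix symbol is smooth away from $0$ and homogeneous of degree zero. Let $\|m\|_*$ be the $C^J$ norm of the symbol on the unit sphere, where $J$ is a large fixed integer.

The kernel of $m\Delta_k$ has $L^1$ norm $O(\|m\|_*)$. This fact and Mikhlin's theorem give

$$
\|mF\|_p\lesssim\|m\|_*\|F\|_p\quad(1<p<\infty),\qquad
\|mF\|_{Y_p}\lesssim\|m\|_*\|F\|_{W^{7,p}}\quad(1\le p<\infty). \tag{2.1}
$$

Summing $\|\nabla m\Delta_kF\|_\infty\lesssim 2^{-|k|}\|m\|_*\|F\|_{W^{2,\infty}}$ gives, for $F\in L^2$,

$$
\|\nabla mF\|_\infty\lesssim\|m\|_*\|F\|_{W^{2,\infty}}. \tag{2.2}
$$

We use Calderón's commutator theorem [16],

$$
\|[u\cdot\nabla,m]F\|_2\lesssim\|m\|_*\|\nabla u\|_\infty\|F\|_2, \tag{2.3}
$$

and the Gagliardo–Nirenberg inequality: for $0\le j\le k$ and $1\le s\le\infty$,

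$$
\|\nabla^jF\|_p\lesssim\|F\|_s^{1-j/k}\|\nabla^kF\|_2^{j/k},\qquad \frac1p=\frac{1-j/k}{s}+\frac j{2k}. \tag{2.4}
$$

### 2.2 The linear operator

Let $\mathbb P$ act as the Leray projection on $u$ and as the identity on $\theta$. Put $\mathcal A(u,\theta)=(N\theta e_3-\mathbf f\times u,-Nu_3)$ and $L=\mathbb P\mathcal A\mathbb P$. Then (B) reads

$$
\partial_tU=LU-\mathbb P(u\cdot\nabla U). \tag{2.5}
$$

Define

$$b(\xi)=(-N\xi_2,\,N\xi_1,\,0,\,\mathbf f\cdot\xi),\qquad 
\Lambda(\xi)=\frac{|b(\xi)|}{|\xi|}=\frac{\sqrt{N^2|\xi_h|^2+(\mathbf f\cdot\xi)^2}}{|\xi|}.$$

Thus $\Lambda^2$ is the Rayleigh quotient of the matrix $M=N^2(I-e_3\otimes e_3)+\mathbf f\otimes\mathbf f$. The eigenvalues of $M$ are $N^2$ and the two roots $\lambda_-^2\le\lambda_+^2$ of

$$\mu^2-(N^2+|\mathbf f|^2)\mu+N^2f_3^2 .$$

At $\mu=N^2$ this polynomial equals $-N^2(f_1^2+f_2^2)$. Hence $0<\lambda_-\le\Lambda\le\lambda_+$, and *the three eigenvalues are distinct when the axis is tilted*. Since

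$$\frac{\lambda_+}{\lambda_-}+\frac{\lambda_-}{\lambda_+}=\frac{N^2+|\mathbf f|^2}{N|f_3|},$$

condition (NR) says exactly that $\lambda_+<2\lambda_-$.

For $\xi_h\ne0$, let $e'=(-\xi_2,\xi_1,0)/|\xi_h|$ and $e''=(\xi/|\xi|)\times e'$. In the orthonormal basis $(e',0),(e'',0),(0,1)$ of the range of $\mathbb P(\xi)$,

$$
L(\xi)=\begin{pmatrix}0&\sigma_1&0\\-\sigma_1&0&\sigma_2\\0&-\sigma_2&0\end{pmatrix},\qquad 
\sigma_1=\frac{\mathbf f\cdot\xi}{|\xi|},\quad\sigma_2=\frac{N|\xi_h|}{|\xi|}.
$$

The kernel of this matrix is spanned by $b$, and its other eigenvalues are $\pm i\Lambda$. Let $\mathcal Q$ be the multiplier with symbol $b\otimes b/|b|^2$, and let $\Pi=\mathbb P-\mathcal Q$. These are the quasi-geostrophic and oscillating projections. We have $L^2=-\Lambda^2\Pi$. Set

$$\Pi_\pm=\tfrac12(\Pi\mp i\Lambda^{-1}L),\qquad S(t)=e^{tL}\Pi=\sum_\pm e^{\pm it\Lambda}\Pi_\pm .$$

These are all multipliers. The operator $S(t)$ preserves real fields, and $\|S(t)\|_*\lesssim\langle t\rangle^J$.

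### 2.3 The Biot–Savart law

Let $\mathcal K$ have symbol $-ib/|b|^2$, which is homogeneous of degree $-1$. Then $\mathcal QU=\mathcal K(N\omega_3+\mathbf f\cdot\nabla\theta)$. By (1.1),

$$
U=W+V,\qquad W=\Pi U,\qquad V=\mathcal QU=V_1+V_2, \tag{2.6}
$$

where

$$
V_1=\mathcal Kq,\qquad V_2=-\mathcal K(\omega\cdot\nabla\theta)=-\mathcal K\operatorname{div}(\theta\omega). \tag{2.7}
$$

Both $\nabla\mathcal K$ and $\mathcal K\operatorname{div}$ are multipliers. Since $q$ is transported by a divergence-free field,

$$
\|q(t)\|_p\lesssim\eta\qquad(1\le p\le\infty). \tag{2.8}
$$

In particular, $q_0=0$ if and only if $U_0=\Pi U_0-\mathcal K\operatorname{div}(\theta_0\omega_0)$. The bilinear map in this equation is bounded on $H^n\cap W^{7,6/5}$. To see this, use the first form of $V_2$ for $\dot H^n$, and the second for $L^2$ and $W^{7,6/5}$. By the contraction principle, every small $W_0=\Pi W_0$ in this space is the wave part of a unique small datum with $q_0=0$.

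### 2.4 Non-resonance

Every number of the form $\pm\Lambda(\xi)$ or $\pm\Lambda(\xi)\pm\Lambda(\xi')\pm\Lambda(\xi'')$ lies in

$$\Sigma=\{\phi\in\mathbb R:\ 2\lambda_--\lambda_+\le|\phi|\le3\lambda_+\}.$$

By (NR), this compact set does not contain $0$. Multiply $1/(i\phi)$ by an even cutoff in $C_c^\infty(\mathbb R\setminus\{0\})$ that equals $1$ on $\Sigma$, and invert the Fourier transform. This gives a real Schwartz function $g$ with

$$
\int_{\mathbb R} g(\tau)\,\partial_\tau e^{i\tau\phi}\,d\tau=1\qquad(\phi\in\Sigma). \tag{2.9}
$$

## 3. Dispersive estimates

We call the setting of Theorem 1 the *tilted case* and that of Theorem 2 the *vertical case*. Put $\Gamma F=(F_1,F_2,\partial_3F)$, and define

$$
\begin{aligned}
&\text{tilted case:}&&Y=Y_{6/5},&&\|F\|_{X(t)}=\langle t\rangle^{2/3}\|F\|_{W^{4,6}};\\
&\text{vertical case:}&&Y=Y_1,&&\|F\|_{X(t)}=\langle t\rangle^{1/2}\big(\|F\|_{W^{3,\infty}}+\|\Gamma F\|_3\big)+\langle t\rangle^{1/3}\|F\|_3 .
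\end{aligned}
$$

**Proposition 4.** *In both cases, $\|S(t)F\|_{X(t)}\lesssim\|F\|_Y$ for $F\in L^2$.*

*Proof.* We use the standard stationary phase bound [17]. If $\phi$ is smooth and real, and its Hessian has rank at least $r$ on the support of $\psi\in C_c^\infty$, then

$$
\sup_x\Big|\int e^{i(x\cdot\xi+t\phi(\xi))}\psi(\xi)\,d\xi\Big|\lesssim\langle t\rangle^{-r/2}. \tag{3.1}
$$

The constant is uniform under small $C^\infty$ perturbations of $\phi$, and for $\psi$ bounded in $C^\infty$ with fixed support.

For $\psi\in C_c^\infty(\mathbb R^3\setminus\{0\})$, put

$$K(t,x)=\int e^{i(x\cdot\xi\pm t\Lambda(\xi))}\psi(\xi)\,d\xi .$$

On frequencies $|\xi|\sim1$, the entries of the kernel of $S(t)$ are sums of two such integrals. Other dyadic frequencies follow by dilation in $x$, because $\Lambda$ has degree zero.

*Tilted case.* We claim that $\nabla^2\Lambda$ has rank at least two everywhere.

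Homogeneity gives $\xi\cdot\nabla\Lambda=0$ and $(\nabla^2\Lambda)\xi=-\nabla\Lambda$. If $\nabla\Lambda(\xi)\ne0$, the matrix of the Hessian form on the pair $\xi,\nabla\Lambda$ therefore has determinant $-|\nabla\Lambda|^4\ne0$.

If $\nabla\Lambda(\xi)=0$, then $\xi$ is an eigenvector of $M$, with eigenvalue $\mu_i$ say. On $\xi^\perp$, the Hessian of $\Lambda^2$ has eigenvalues $2(\mu_j-\mu_i)/|\xi|^2$, $j\ne i$. These are nonzero, which proves the claim.

Thus $\|K(t)\|_\infty\lesssim\langle t\rangle^{-1}$. Interpolating with the $L^2$ bound and rescaling,

$$\|S(t)\Delta_kF\|_6\lesssim2^{2k}\langle t\rangle^{-2/3}\|\Delta_kF\|_{6/5}.$$

Multiply by $(1+2^k)^4$ and sum over $k$.

*Vertical case.* We first prove

$$
\|K\|_\infty\lesssim\langle t\rangle^{-1/2},\qquad\|K\|_3\lesssim\langle t\rangle^{-1/3},\qquad
\|K\|_3\lesssim\langle t\rangle^{-1/2}\ \text{ if }\psi|_{\xi_3=0}=0. \tag{3.2}
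$$

Let $\rho=|\xi_h|$ and $y=\xi_3/\rho$. For any function $h(y)$, direct differentiation gives

$$
\det\nabla^2_{(\rho,\xi_3)}h(y)=-\frac{h'(y)^2}{\rho^4},\qquad 
\det\nabla_\xi^2h(y)=\frac{y\,h'(y)^3}{\rho^6}. \tag{3.3}
$$

We have $\Lambda=h(y)$ with $h^2=(N^2+f^2y^2)/(1+y^2)$. Since $N\ne|f|$, $h'(y)\ne0$ for $y\ne0$. So $\nabla^2\Lambda$ is nondegenerate off the plane $\xi_3=0$ and the axis $\xi_h=0$.

Fix a small $\delta_0$. Split $\psi$ into one piece supported away from the plane and the axis, and dyadic pieces on which $|\xi_3|\sim\delta$ or $|\xi_h|\sim\delta$, with $\delta\le\delta_0$. The first piece contributes $O(\langle t\rangle^{-3/2})$ in $L^\infty$ and $O(1)$ in $L^2$. It therefore contributes $O(\langle t\rangle^{-1/2})$ in $L^3$.

Near the plane, set $\xi=(\xi_h',\delta\xi_3')$ and $d=1$. Near the axis, set $\xi=(\delta\xi'_h,\xi'_3)$ and $d=2$. The rescaled amplitudes are bounded in $C^\infty$ and supported in a fixed compact subset of $\{\xi_h'\ne0,\ \xi_3'\ne0\}$. On this set $\Lambda=\text{const}+\delta^2\phi_\delta(\xi')$. As $\delta\to0$, $\phi_\delta$ converges in $C^\infty$ to

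$$\frac{f^2-N^2}{2N}\,\frac{(\xi_3')^2}{|\xi_h'|^2}\quad(d=1),\qquad\qquad
\frac{N^2-f^2}{2|f|}\,\frac{|\xi_h'|^2}{(\xi_3')^2}\quad(d=2).$$

Both limits have nondegenerate Hessian, by (3.3). If $\delta_0$ is small, (3.1), Plancherel's theorem and Hölder's inequality bound the corresponding pieces of $K$ by

$$\|K_\delta\|_\infty\lesssim\delta^d\langle\delta^2t\rangle^{-3/2},\qquad
\|K_\delta\|_2\lesssim\delta^{d/2},\qquad
\|K_\delta\|_3\lesssim\delta^{2d/3}\langle\delta^2t\rangle^{-1/2}.$$

If $\psi$ vanishes on $\xi_3=0$, the bounds with $d=1$ gain a factor $\delta$. Summing over dyadic $\delta$ proves (3.2).

When $\xi_3=0$, the range of $\Pi_\pm(\xi)$ is orthogonal to $(\xi_1,\xi_2,0,0)$ and to $(-\xi_2,\xi_1,0,0)$. Hence the symbol of $\Gamma\Pi_\pm$ vanishes on this plane, and the last bound in (3.2) applies to $\Gamma S(t)$. Young's inequality and rescaling now give

$$\|S(t)\Delta_kF\|_{X(t)}\lesssim 2^{2k}(1+2^k)^4\|\Delta_kF\|_1 .$$

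Summing over $k$ completes the proof. ∎

## 4. A quartic energy estimate

Let $U\neq0$ be a solution with $\eta<\infty$. Put $r=q/\sqrt\eta$, with $r=0$ if $\eta=0$. Define

$$E^2=\|U\|_2^2+\sum_{|\alpha|=n}\|\partial^\alpha U\|_2^2+\sum_{|\alpha|=n-1}\|\partial^\alpha r\|_2^2,$$

$$z=\|U\|_{W^{3,\infty}},\qquad \zeta^2=z^2+\eta+\|\nabla V_1\|_\infty .$$

**Proposition 5.** *There are $\zeta_0,C_1>0$ such that, if $\zeta\le\zeta_0$ on $[0,T]$, then for $t\le T$,*

$$
E(t)\le2E(0)\exp\Big\{C_1e^{C_1\eta t}\Big(1+\int_0^tz(s)^2\,ds\Big)\Big\}. \tag{4.1}
$$

*Proof.* **Step 1: basic bounds.** At a fixed time, define the norm

$$[a]=\zeta^{-1}\|a\|_\infty+E^{-1}\|\nabla^{n-1}a\|_2 .$$

By (2.4),

$$
\|\nabla^ja\|_{2(n-1)/j}\lesssim[a]\,\zeta^{1-\frac j{n-1}}E^{\frac j{n-1}}\qquad(0\le j\le n-1). \tag{4.2}
$$

For $0\le j_i\le n-1$, Hölder's inequality then gives

$$
\big\|\,|\nabla^{j_1}a_1|\,|\nabla^{j_2}a_2|\,\big\|_2\lesssim\zeta E\,[a_1][a_2]\qquad\text{if }j_1+j_2=n-1, \tag{4.3}
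$$

$$
\int\prod_{i=1}^k|\nabla^{j_i}a_i|\,dx\lesssim\zeta^{k-2}E^2\prod_{i=1}^k[a_i]\qquad\text{if }\sum_i j_i=2(n-1). \tag{4.4}
$$

In particular, $[a_1a_2]\lesssim\zeta[a_1][a_2]$.

For every multiplier $m$,

$$
[\nabla mU]\lesssim\|m\|_*,\qquad[r]\lesssim1,\qquad[\nabla V]\lesssim\zeta. \tag{4.5}
$$

The first two bounds follow from (2.2) and (2.8). For the third, we have $\|\nabla V_1\|_\infty\le\zeta^2$ and $\|\nabla^nV_1\|_2\lesssim\sqrt\eta\,E\le\zeta E$. By (2.7), (2.2) and (4.3), we also have

$$\|\nabla V_2\|_\infty\lesssim\|\theta\omega\|_{W^{2,\infty}}\lesssim z^2,\qquad
\|\nabla^nV_2\|_2\lesssim\|\nabla^{n-1}(\omega\cdot\nabla\theta)\|_2\lesssim\zeta E .$$

Next, if $m=m\mathbb P$, then

$$
D_t\nabla mU=\nabla mLU+R_m,\qquad[R_m]\lesssim\|m\|_*\,\zeta. \tag{4.6}
$$

To prove this, note from (2.5) that $D_t\,mU=mLU+\mathcal C$, where $\mathcal C=[u\cdot\nabla,m]U$. Thus $R_m$ equals $\nabla\mathcal C$ plus products of $\nabla u$ with $\nabla mU$. These products satisfy the required bound. By (2.2), $\|\nabla\mathcal C\|_\infty\lesssim\|m\|_*z^2$. For $|\alpha|=n$,

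$$\partial^\alpha\mathcal C=[u\cdot\nabla,m]\partial^\alpha U+[\partial^\alpha,u\cdot\nabla]mU-m[\partial^\alpha,u\cdot\nabla]U .$$

Each term is $O(\|m\|_*\zeta E)$ in $L^2$: the first by (2.3), the other two by (4.3). This proves (4.6).

**Step 2: differentiating cubic integrals.** Call

$$\mathcal J(a_1,a_2,a_3)=\int\partial^{\beta_1}a_1\,\partial^{\beta_2}a_2\,\partial^{\beta_3}a_3\,dx$$

*balanced* if $|\beta_i|\le n-1$ for each $i$ and $\sum_i|\beta_i|=2(n-1)$.

Since $\operatorname{div}u=0$, we may differentiate $\mathcal J$ in time by applying $D_t$ to each factor. The difference $D_t\partial^\beta a-\partial^\beta D_ta$ is a sum of products $\partial^\gamma\nabla u\;\partial^{\gamma'}a$ with $|\gamma|+|\gamma'|=|\beta|$. Hence (4.4) with $k=4$ gives

$$
\begin{aligned}
\frac d{dt}\mathcal J(a_1,a_2,a_3)={}&\mathcal J(D_ta_1,a_2,a_3)+\mathcal J(a_1,D_ta_2,a_3)+\mathcal J(a_1,a_2,D_ta_3)\\
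&+O\big(\zeta^2E^2[a_1][a_2][a_3]\big).
\end{aligned}\tag{4.7}
$$

We apply this only when each $a_i$ is $r$ or a component of $\nabla mU$. No regularity beyond $H^n$ is then needed. By (4.2) and (4.6), each factor and its material derivative are locally bounded in time in the same space $L^{p_i}$, with $\sum1/p_i=1$. After composing with the volume-preserving flow of $u$, the computation is the ordinary product rule, valid for almost every $t$.

**Step 3: the modified energy.** Since the linear terms are skew-symmetric and $D_tr=0$,

$$\frac d{dt}E^2=\mathcal T(U,U,U)+\mathcal T'(U,r,r),$$

where

$$\mathcal T(F,F',F'')=-2\sum_{|\alpha|=n}\int[\partial^\alpha,F\cdot\nabla]F'\cdot\partial^\alpha F''\,dx,$$

$$\mathcal T'(F,r,r)=-2\sum_{|\alpha|=n-1}\int[\partial^\alpha,F\cdot\nabla]r\;\partial^\alpha r\,dx .$$

By the Leibniz rule, $\mathcal T$ is a linear combination of balanced integrals in the components of $\nabla F,\nabla F',\nabla F''$. Likewise, $\mathcal T'$ is a linear combination of balanced integrals in $\nabla F,r,r$.

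Put $W_\tau=S(\tau)U(t)$ and

$$\Phi(t,\tau)=\mathcal T(W_\tau,W_\tau,W_\tau)+\mathcal T'(W_\tau,r,r).$$

By (4.4) and (4.5), every term containing $V$ is $O(\zeta^2E^2)$. Therefore

$$
\frac d{dt}E^2=\Phi(t,0)+O(\zeta^2E^2),\qquad|\Phi(t,\tau)|\lesssim\langle\tau\rangle^{3J}\zeta E^2. \tag{4.8}
$$

By (4.6), $D_t\nabla W_\tau=\partial_\tau\nabla W_\tau+R_{S(\tau)}$. So (4.7) and (4.4) give

$$
\partial_t\Phi=\partial_\tau\Phi+O\big(\langle\tau\rangle^{3J}\zeta^2E^2\big). \tag{4.9}
$$

In Fourier variables, $\Phi(t,\cdot)$ is a superposition of functions $e^{i\tau\phi}$ with $\phi\in\Sigma$. The superposition converges absolutely. Indeed, in each balanced integral the factor with the fewest derivatives has an integrable Fourier transform, and the other two factors lie in $L^2$. Hence (2.9) gives

$$\int g(\tau)\,\partial_\tau\Phi(t,\tau)\,d\tau=\Phi(t,0).$$

Define $\mathcal E=E^2-\int g(\tau)\Phi(t,\tau)\,d\tau$. By (4.8) and (4.9),

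$$|\mathcal E-E^2|\lesssim\zeta E^2,\qquad|\mathcal E'|\lesssim\zeta^2E^2 .$$

For small $\zeta_0$, Gronwall's inequality yields

$$
E(t)\le2E(0)e^{CI(t)},\qquad I(t)=\int_0^t\zeta^2\,ds. \tag{4.10}
$$

If $\eta=0$, then $\zeta=z$ and the proof is complete.

**Step 4: the logarithmic estimate.** Let $Z=-\Lambda^{-2}LU$. Since $-\Lambda^{-2}L^2=\Pi$, (4.5) and (4.6) give the pointwise bounds

$$\nabla Z=O(\zeta),\qquad D_t\nabla Z=\nabla W+O(\zeta^2).$$

Put $G_i=\partial_iq+(\partial_iZ)\cdot\nabla q$. For small $\zeta_0$, $|G|$ is comparable to $|\nabla q|$. Using $D_t\partial_iq=-(\partial_iU)\cdot\nabla q$, we find

$$D_tG_i=-(\partial_iV)\cdot\nabla q+O(\zeta^2|\nabla q|)=O(\zeta^2|G|).$$

Hence $\|\nabla q(t)\|_\infty\lesssim\eta\, e^{CI(t)}$. Together with (2.8) and Bernstein's inequality, this gives

$$\|\nabla V_1\|_\infty\lesssim\sum_k\|\Delta_kq\|_\infty\lesssim\eta\sum_k\min\big(2^{3k},\,1,\,2^{-k}e^{CI}\big)\lesssim\eta(1+I).$$

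Thus $I'\le z^2+C\eta(1+I)$, and so

$$1+I(t)\le e^{C\eta t}\Big(1+\int_0^tz^2\,ds\Big).$$

Inserting this into (4.10) proves (4.1). ∎

## 5. The normal form

Define

$$B(F,F')=-\Pi(F\cdot\nabla F'),\qquad
\mathcal H(F,F')=\int g(\tau)\,S(-\tau)B\big(S(\tau)F,S(\tau)F'\big)\,d\tau .$$

By (2.5), $\partial_tW=LW+B(U,U)$. In Fourier variables, $S(-\tau)B(S(\tau)W,S(\tau)W)$ contains only time frequencies in $\Sigma$. Differentiate it in $\tau$ and integrate against $g$. By (2.9),

$$\mathcal H(LW,W)+\mathcal H(W,LW)-L\mathcal H(W,W)=B(W,W).$$

Hence $\widetilde W=W-\mathcal H(W,W)$ satisfies $\partial_t\widetilde W=L\widetilde W+\mathcal N$, where

$$
\mathcal N=B(V,U)+B(W,V)-\mathcal H(B(U,U),W)-\mathcal H(W,B(U,U)). \tag{5.1}
$$

Both $\widetilde W$ and $\mathcal N$ lie in the range of $\Pi$, so

$$
\widetilde W(t)=S(t)\widetilde W(0)+\int_0^tS(t-s)\mathcal N(s)\,ds. \tag{5.2}
$$

Let $1<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2\le1$. By (2.1), Hölder's inequality and the rapid decay of $g$,

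$$
\|B(F,F')\|_{Y_p}+\|\mathcal H(F,F')\|_{Y_p}\lesssim\|F\|_{W^{8,p_1}}\|F'\|_{W^{8,p_2}}. \tag{5.3}
$$

If $p>1$, the same argument and (2.7) give

$$
\|B(U,U)\|_{W^{8,p}}+\|\mathcal H(W,W)\|_{W^{8,p}}+\|V_2\|_{W^{8,p}}\lesssim|U|_{p_1}|U|_{p_2}. \tag{5.4}
$$

**Lemma 6.** *We have*

$$
\|\mathcal N\|_{Y_{6/5}}\lesssim|V_1|_2|U|_3+|U|_6^2|U|_2, \tag{5.5}
$$

$$
\|\mathcal N\|_{Y_1}\lesssim|V_1|_{12/7}|U|_{12/5}+|U|_3^3. \tag{5.6}
$$

*If $U$ is axisymmetric, then $|U|_3^3$ in (5.6) can be replaced by $|U|_3^2\,|\Gamma U|_3$.*

*Proof.* Insert $V=V_1+V_2$ into (5.1). The terms containing $V_1$ are bounded directly by (5.3).

Each remaining term pairs $U$ or $W$ with one of the quadratic expressions $V_2$ and $B(U,U)$. For (5.5), place the quadratic expression in $W^{8,3}$ and the other factor in $W^{8,2}$. For (5.6), place them in $W^{8,3/2}$ and $W^{8,3}$. Then apply (5.3) and (5.4).

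For the last assertion it suffices to show that

$$
\|B(U,U)\|_{W^{8,3/2}}+\|V_2\|_{W^{8,3/2}}\lesssim|U|_3\,|\Gamma U|_3. \tag{5.7}
$$

Every term of $u\cdot\nabla U=u_1\partial_1U+u_2\partial_2U+u_3\partial_3U$ contains a component of $\Gamma U$. This bounds $B(U,U)$.

Next, put $\omega'=\operatorname{curl}(u_1,u_2,0)$. Then

$$\omega\cdot\nabla\theta=\operatorname{div}(\theta\omega')+\big(\partial_2u_3\,\partial_1\theta-\partial_1u_3\,\partial_2\theta\big).$$

The bracket vanishes when $u_3$ and $\theta$ are axisymmetric. So $V_2=-\mathcal K\operatorname{div}(\theta\omega')$, and (5.7) follows. ∎

## 6. Proof of Theorems 1 and 2

Put $\kappa=10/n\le1/100$. In Theorem 2 we have $\eta\lesssim\varepsilon$ by (1.1), so $\eta$ is small in all cases. In Theorem 2(a), axisymmetry is preserved by uniqueness.

Replace $\varepsilon$ by $\max(\varepsilon,\eta^{1/4})$. This changes nothing if $\eta=0$. It also leaves the claimed lifespans unchanged, because $n/160\ge1$. We may therefore assume that the data have norm at most $\varepsilon$ and that

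$$\eta\le\varepsilon^4 .$$

In particular, $E(0)\lesssim\varepsilon$. With $C_1$ from Proposition 5, define

$$
T_\sharp=\begin{cases}
(2C_1\eta)^{-1}\log\log\eta^{-1}\quad(\infty\text{ if }\eta=0)&\text{for Theorem 1},\\
\eta^{-1}&\text{for Theorem 2(a)},\\
\min(\eta^{-1},\varepsilon^{-1/(4\kappa)})&\text{for Theorem 2(b)}.
\end{cases}
$$

Note that $1/(4\kappa)=n/40$.

Let $T<T^*$ and $T\le T_\sharp$. Assume that, on $[0,T]$,

$$
\|U(t)\|_{X(t)}+\langle t\rangle^{-\kappa}E(t)\le A\varepsilon. \tag{6.1}
$$

Here $A\ge1$ is a large constant, and $\varepsilon$ is small depending on $A$. Implicit constants below do not depend on $A$. We will improve the bound in (6.1) to $A\varepsilon/2$.

**Step 1: the term $V_1$.** Suppose $\eta>0$, since otherwise $V_1=0$. For $t\le T_\sharp$ and small $\eta$, we have $\langle t\rangle\le\eta^{-1-\kappa}$. Hence $\eta\le\langle t\rangle^{-1+\kappa}$, and

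$$\|\nabla^nV_1\|_2\lesssim\sqrt\eta\,E\lesssim1 .$$

The Hardy–Littlewood–Sobolev inequality and (2.8) give $\|V_1\|_s\lesssim\eta$ for $3/2<s<\infty$.

Apply (2.4) with $k=n$, $j\le9$ and $12/7\le p\le6$. Since $j/n<1/100$, the corresponding exponent $s$ lies in $(3/2,\infty)$. We obtain

$$
|V_1|_p\lesssim\eta^{1-\kappa}\le\min\big(\varepsilon\langle t\rangle^{-2/3},\ \varepsilon^\kappa\langle t\rangle^{-1+3\kappa}\big),\qquad\tfrac{12}7\le p\le6. \tag{6.2}
$$

For the last inequality, write $\eta^{1-\kappa}=\eta^{1/4}\eta^{3/4-\kappa}=\eta^\kappa\eta^{1-2\kappa}$.

By Sobolev embedding, $\|V_1\|_{X(t)}\lesssim\varepsilon$. Also $\zeta\le\zeta_0$ for small $\varepsilon$, so Proposition 5 applies.

**Step 2: the energy.** In the tilted case $z\lesssim A\varepsilon\langle t\rangle^{-2/3}$, so $\int_0^tz^2\le1$. By (4.1),

$$
E(t)\lesssim\varepsilon\exp\big(2C_1e^{C_1\eta t}\big). \tag{6.3}
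$$

For $t\le1/\eta$ this is $O(\varepsilon)$. For $1/\eta\le t\le T_\sharp$,

$$e^{C_1\eta t}\le(\log\eta^{-1})^{1/2}\le(\log t)^{1/2},$$

and $\exp(2C_1\sqrt{\log t})\lesssim t^\kappa$.

In the vertical case $\eta t\le1$ and $\int_0^tz^2\le A^2\varepsilon^2\log\langle t\rangle$. By (4.1),

$$
E(t)\lesssim\varepsilon\langle t\rangle^{CA^2\varepsilon^2}. \tag{6.4}
$$

In both cases, $E(t)\lesssim\varepsilon\langle t\rangle^\kappa$.

**Step 3: the nonlinearity.** For $2\le p\le6$, interpolation and the embedding $H^{n-1}\subset W^{n-3,p}$ give

$$|F|_p\lesssim\|F\|_p^{1-\vartheta}\|F\|_{H^{n-1}}^\vartheta,\qquad\vartheta=\frac9{n-3}.$$

We have $\vartheta(1+\kappa)\le\kappa$. So under (6.1), passing from $\|\cdot\|_p$ to $|\cdot|_p$ costs at most a factor $\langle t\rangle^\kappa$ in the decay bounds. Using also Hölder's inequality, we get in both cases

$$|U|_2\lesssim A\varepsilon\langle t\rangle^\kappa,\qquad
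|U|_{12/5}\lesssim A\varepsilon\langle t\rangle^{-1/6+\kappa},\qquad
|U|_3\lesssim A\varepsilon\langle t\rangle^{-1/3+\kappa}.$$

In addition,

$$|U|_6\lesssim A\varepsilon\langle t\rangle^{-2/3+\kappa}\ \ \text{(tilted case)},\qquad
|\Gamma U|_3\lesssim A\varepsilon\langle t\rangle^{-1/2+\kappa}\ \ \text{(vertical case)}.$$

By (6.2), the terms of Lemma 6 containing $V_1$ are $O(A\varepsilon^{1+\kappa}\langle t\rangle^{-7/6+4\kappa})$. The cubic terms are bounded by $CA^3\varepsilon^3$ times

$$
\begin{cases}
\langle t\rangle^{-4/3+3\kappa}&\text{for Theorem 1},\\
\langle t\rangle^{-7/6+3\kappa}&\text{for Theorem 2(a)},\\
\langle t\rangle^{-1+3\kappa}&\text{for Theorem 2(b)}.
\end{cases}
$$

In the last case $\varepsilon\langle t\rangle^{4\kappa}\lesssim1$, by the definition of $T_\sharp$. Since $5\kappa<1/6$, in every case

$$
\|\mathcal N(t)\|_Y\lesssim A^3\varepsilon^{1+\kappa}\langle t\rangle^{-1-\kappa}. \tag{6.5}
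$$

**Step 4: closing the bootstrap.** By (2.1) and (5.3), $\|\widetilde W(0)\|_Y\lesssim\varepsilon$. For $0<a<1$,

$$\int_0^t\langle t-s\rangle^{-a}\langle s\rangle^{-1-\kappa}\,ds\lesssim\langle t\rangle^{-a}.$$

So (5.2), Proposition 4 and (6.5) give

$$\|\widetilde W(t)\|_{X(t)}\lesssim\varepsilon+A^3\varepsilon^{1+\kappa}.$$

Now write $U=\widetilde W+V_1+\mathcal R$, where $\mathcal R=\mathcal H(W,W)+V_2$. By (5.4), in both cases

$$
\|\mathcal R\|_{W^{8,3/2}}\lesssim|U|_3^2\lesssim A^2\varepsilon^2\langle t\rangle^{-2/3+2\kappa}. \tag{6.6}
$$

In the tilted case we also have

$$\|\mathcal R\|_{W^{8,3}}\lesssim|U|_6^2\lesssim A^2\varepsilon^2\langle t\rangle^{-4/3+2\kappa}.$$

Sobolev embedding gives $\|\mathcal R\|_{X(t)}\lesssim A^2\varepsilon^2$ in both cases. Together with Steps 1 and 2,

$$\|U(t)\|_{X(t)}+\langle t\rangle^{-\kappa}E(t)\le C_2\big(\varepsilon+A^3\varepsilon^{1+\kappa}\big),$$

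where $C_2$ does not depend on $A$.

Choose $A\ge4C_2$ so large that (6.1) holds strictly at $t=0$. Then take $\varepsilon$ small enough for the steps above and for $A^3\varepsilon^\kappa\le1$. This improves (6.1) by a factor of two.

The left side of (6.1) is continuous in $t$, so (6.1) holds on $[0,T^*)\cap[0,T_\sharp]$. The continuation criterion gives $T^*\ge T_\sharp$. This proves all the lifespan bounds. When $\eta=0$, the stated estimates follow from (6.1), (6.3) and (6.4).

**Step 5: scattering.** Suppose $\eta=0$, in the setting of Theorem 1 or Theorem 2(a). Bernstein's inequality gives $\|\mathcal N\|_2\lesssim\|\mathcal N\|_Y$. By (6.5), the integral in

$$W_\infty=\widetilde W(0)+\int_0^\infty S(-s)\mathcal N(s)\,ds$$

converges in $L^2$. By (5.2), $\|\widetilde W(t)-S(t)W_\infty\|_2\to0$. Finally, $U-\widetilde W=\mathcal R$ tends to zero in $L^2$ by (6.6). Hence $\|U(t)-S(t)W_\infty\|_2\to0$. ∎

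## 7. Proof of Theorem 3

We now work on $\mathbb R^2$, with all symbols restricted to $\xi_2=0$. Since $q=0$, we have $V_1=r=0$ and $V=-\mathcal K\operatorname{div}(\theta\omega)$.

Steps 1–3 of Proposition 5, formulas (5.1)–(5.4), and (5.6) use only algebraic identities and (2.1)–(2.4). These all hold in two dimensions. Thus, while $z$ is small,

$$
E(t)\le2E(0)\exp\Big(C\int_0^tz^2\,ds\Big),\qquad\|\mathcal N\|_{Y_1}\lesssim|U|_3^3. \tag{7.1}
$$

The dispersive estimate changes. By the first formula in (3.3), the Hessian of $\Lambda$ is nondegenerate off the two coordinate axes. The same holds for the two limiting phases in Section 3. The dyadic decomposition used there now gives, near each axis,

$$\|K_\delta\|_\infty\lesssim\delta\langle\delta^2t\rangle^{-1},\qquad
\|K_\delta\|_2\lesssim\delta^{1/2},\qquad
\|K_\delta\|_3\lesssim\delta^{2/3}\langle\delta^2t\rangle^{-1/3}.$$

The piece away from the axes obeys the same bounds with $\delta=1$. Summing over $\delta$,

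$$\|K\|_\infty\lesssim\langle t\rangle^{-1/2},\qquad\|K\|_3\lesssim\langle t\rangle^{-1/3}\log(2+t).$$

By Young's inequality and rescaling, Proposition 4 holds with $Y=Y_1$ and

$$\|F\|_{X(t)}=\langle t\rangle^{1/2}\|F\|_{W^{3,\infty}}+\langle t\rangle^{1/3-\kappa}\|F\|_3 .$$

Assume (6.1) with this norm on $[0,T]$, where $T<T^*$ and $T\le\varepsilon^{-1/(7\kappa)}=\varepsilon^{-n/70}$. Then

$$\int_0^Tz^2\,ds\lesssim A^2\varepsilon^2\log(1/\varepsilon)\le1,$$

so $E\lesssim\varepsilon$ by (7.1). Interpolation gives $|U|_3\lesssim A\varepsilon\langle t\rangle^{-1/3+2\kappa}$. By (7.1) and (5.4),

$$\|\mathcal N\|_{Y_1}\lesssim A^3\varepsilon^3\langle t\rangle^{-1+6\kappa}\lesssim A^3\varepsilon^2\langle t\rangle^{-1-\kappa},\qquad
\|\mathcal R\|_{W^{8,3/2}}\lesssim A^2\varepsilon^2\langle t\rangle^{-2/3+4\kappa}.$$

Formula (5.2) and Sobolev embedding now give $\|U(t)\|_{X(t)}\lesssim\varepsilon+A^3\varepsilon^2$. Choosing $A$ large and then $\varepsilon$ small improves (6.1). By continuity and the continuation criterion, the solution exists up to time $\varepsilon^{-n/70}$, with $E\lesssim\varepsilon$ throughout. ∎
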